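\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\real{\mathbb{R}}
\def\Prob{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\BB{\mathcal{B}}
\def\PP{\mathcal{P}}
\def\UU{\mathcal{U}}
\def\YY{\mathcal{Y}}
\def\NN{\mathcal{N}}
\def\Diff{\mathrm{Diff}}
\def\one{\mathbf{1}}

\begin{document}

\title[Sensitive dependence and spectral gaps]
{Sensitive dependence and spectral gaps for almost every diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine when the Perron--Frobenius operator of a typical $C^\infty$
diffeomorphism is quasi-compact on a Banach space of distributions. Call $T$
exponentially sensitive on a trapping region if every ball of radius $\epsilon$
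reaches a fixed size within $O(|\log\epsilon|)$ iterates. For almost every $T$,
in any dimension, we prove that this property is equivalent to a spectral gap
without periodic physical measures. It is also equivalent to exponential
convergence of volume to finitely many non-atomic, exponentially mixing physical
measures, up to a period. We assume no hyperbolicity, no invariant cone field and
no invariant volume.
\end{abstract}

\maketitle

\section{Introduction}

Consider a $C^\infty$ diffeomorphism $T$ of a closed Riemannian manifold $X$ of
dimension $d$, with normalized volume $m$. We identify a function $u$ with the
measure $u\,dm$. The transfer operator with weight $g$ acts on distributions by
\[
\PP_g w=T_*(gw),
\]
and $\PP=\PP_1$ is the Perron--Frobenius operator. Near a hyperbolic attractor,
$\PP$ is quasi-compact on suitable Banach spaces of distributions
\cite{BKL,GL,BT}, and the statistical properties of $T$ follow from this. Our aim
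is to find out what is really needed for such a space to exist.

A \emph{trapping region} is a non-empty compact set $V$ with
$T(V)\subset\operatorname{int}V$. The case $V=X$ is allowed. We say that $T$ is
\emph{exponentially sensitive} on $V$ if there is $a>0$ such that, for all
$x\in V$ and $0<\epsilon<a$,
\begin{equation}\label{sens}
\operatorname{diam}T^n(B(x,\epsilon))\ge a
\quad\text{for some } 0\le n\le a^{-1}\log(1/\epsilon).
\end{equation}

Let $C^r(V)$ be the space of $C^r$ functions supported in $V$. We say that $T$ has
a \emph{spectral gap} on $V$ if, for some integer $r\ge1$, there is a Banach space
$\BB$ of distributions supported in $V$ such that
\begin{itemize}
\item the inclusions $C^r(V)\subset\BB\subset\mathcal D'(X)$ are continuous, and
$\BB\cap L^\infty$ is dense in $\BB$;
\item $\PP_g$ acts on $\BB$ with norm at most $C\|g\|_{C^r}$, for every smooth $g$;
\item the essential spectral radius satisfies $r_{ess}(\PP|_\BB)<1$.
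\end{itemize}
The \emph{basin} of an invariant probability measure is the set of points whose
empirical measures converge to it. The measure is \emph{physical} if its basin has
positive volume. Our main result is the following.

\begin{theorem}\label{main}
There is a compactly supported probability measure on $\Diff^\infty(X)$, carried
by any prescribed neighborhood of the identity, with the following property. Let
$T_\circ\in\Diff^\infty(X)$ be arbitrary. For almost every $f$, and for every
trapping region $V$ of $T=T_\circ\circ f$, these conditions are equivalent:
\begin{enumerate}
\item (Sensitivity) $T$ is exponentially sensitive on $V$.
\item (Spectrum) $T$ has a spectral gap on $V$, and no physical measure in $V$ is
carried by a periodic orbit.
\item (Statistics) For some $p\ge1$, the map $T^p$ has non-atomic physical
measures $\mu_1,\dots,\mu_q$ in $V$ whose basins $B_1,\dots,B_q$ cover almost all
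of $V$. Moreover, there are $C>0$ and $\theta<1$ such that, for $n\ge0$,
$u\in C^1(V)$ and $\phi,v\in C^1(X)$,
\begin{align*}
\Bigl|\int u\cdot v\circ T^{pn}\,dm-\sum_i\int_{B_i}u\,dm\int v\,d\mu_i\Bigr|
&\le C\theta^n\|u\|_{C^1}\|v\|_{C^1},\\
\Bigl|\int \phi\cdot v\circ T^{pn}\,d\mu_i-\int\phi\,d\mu_i\int v\,d\mu_i\Bigr|
&\le C\theta^n\|\phi\|_{C^1}\|v\|_{C^1}.
\end{align*}
\end{enumerate}
\end{theorem}

The perturbation $f$ is drawn once, and then the same map $T$ is iterated. Thus
``almost every'' is meant in the sense of prevalence \cite{HSY}. The implications
$(2)\Rightarrow(3)\Rightarrow(1)$ hold for every $T$, and the substance of the
theorem is $(1)\Rightarrow(2)$. Here an exceptional set cannot be avoided: the
product of a hyperbolic toral automorphism with the identity of a circle is
exponentially sensitive and has no physical measure.

\smallskip

{\bf Partially hyperbolic attractors.}
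Condition (\ref{sens}) is purely metric. It places no restriction on homoclinic
tangencies, on zero Lyapunov exponents or on the contraction of volume. It is
also immediate in many cases. Suppose, for example, that the tangent bundle over
$\bigcap_{n\ge0}T^n(V)$ has a dominated splitting $E^u\oplus E^{cs}$ with
$E^u\ne0$ uniformly expanded. After a bounded number of iterates, a ball contains
a curve of comparable size which is tangent to the unstable cone field, and this
curve grows exponentially until it has a fixed diameter. Hence:

\begin{corollary}\label{PH}
For almost every $T$, conditions (2) and (3) hold on every trapping region whose
attractor has such a splitting, whatever the behavior of $T$ along $E^{cs}$.
\end{corollary}

In particular, the finiteness of physical measures conjectured by Palis \cite{Pa}
holds almost surely in this class, and more generally under (\ref{sens}).

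\smallskip

{\bf Organization of the paper.}
Section~\ref{Sdef} defines the random perturbation and a decomposition of $\PP$
into low and high frequencies. Section~\ref{Sprelim} collects three volume
estimates and one probability estimate. The main difficulty is that an orbit may
return to a place where it has already used the randomness. In
Section~\ref{Srec} we prove a large deviation bound for the number of such
returns. In Section~\ref{Shigh} we deduce that a distribution which stays at high
frequency for long enough is exponentially small in a weak norm. The space $\BB$
is built from this estimate in Section~\ref{Sspace}, and Theorem~\ref{main} is
proved in Section~\ref{Smain}. The only substantial result that we quote is
Yomdin's reparametrization theorem (Theorem~\ref{Yomdin}).

\smallskip

{\bf Comments.}
The spaces of Blank--Keller--Liverani \cite{BKL}, Gou\"ezel--Liverani \cite{GL}
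and Baladi--Tsujii \cite{BT} are built from invariant cones. We keep from
\cite{BT} the idea of following a distribution through frequency scales, but the
decay now comes from averaging over the parameter.

In the presence of a neutral direction, Tsujii \cite{Ts} proved finiteness of
physical measures for generic partially hyperbolic surface endomorphisms.
Castorrini and Liverani \cite{CL} obtained quasi-compactness for a class of such
maps. Tsujii and Zhang \cite{TZ} proved exponential convergence for all
diffeomorphisms near the time-one map of a generic volume-preserving Anosov flow
in dimension three. Under non-uniform hyperbolicity, exponential mixing follows
from Young towers \cite{You} or from the strong positive recurrence of
Buzzi--Crovisier--Sarig \cite{BCS} (see also \cite{COSY}). All of these are
sufficient conditions. The model for an equivalence such as Theorem~\ref{main} is
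one-dimensional: Nowicki--Sands \cite{NS} and Rivera-Letelier \cite{RL}
characterized exponential mixing for interval maps with non-flat critical points.

Several tools are borrowed. Noise drawn afresh at each step is known to simplify
non-hyperbolic problems \cite{BXY,DDZ}, and our perturbation imitates such noise
until the orbit returns. The use of interpolating polynomials to perturb one point
of a recurrent orbit comes from Kaloshin and Hunt \cite{KH}. The coding in
Lemma~\ref{thin} is that of Ziv and Lempel \cite{ZL}. The space $\BB$ has the
renewal structure of a tower \cite{You} and is presented through atoms, as in
\cite{AS}. The appendix follows standard arguments \cite{BKL,BG}.

\section{Definition of the random perturbation}\label{Sdef}

For each integer $j\ge j_0$, fix a maximal $e^{-j}$-separated subset of $X$. A
\emph{cell of level $j$} is a pair $b=(j,\zeta_b)$ with $\zeta_b$ in this set. Put
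\[
U'_b=B(\zeta_b,2e^{-j}),\qquad U_b=B(\zeta_b,5e^{-j}).
\]
We divide the cells of each level into $\nu$ \emph{colors}, with $\nu$ independent
of $j$, so that the sets $U_b$ of one level and one color are disjoint.

Fix a smooth $\chi:\real^d\to[0,1]$ which equals $1$ on $B(0,3)$ and is supported
in $B(0,4)$. In normal coordinates at $\zeta_b$, set
\[
f_b(x)=x+\chi(e^jx)\Phi_b(x),\qquad
\Phi_b(x)=e^{-j^2}\sum_{|\beta|\le j}\omega_{b,\beta}\,x^\beta,
\qquad\omega_{b,\beta}\in[-2,2]^d.
\]
Write $\omega_b=(\omega_{b,\beta})_\beta$ and $\omega=(\omega_b)_b$. For each $r$,
the sum of $\|f_b-\mathrm{id}\|_{C^r}$ over the cells of level at least $j$ is
$O(e^{-j^2/2})$. List the cells as $b_1,b_2,\dots$ by increasing level. If $j_0$
is large, then
\[
f_\omega=\lim_{n\to\infty}f_{b_1}\circ\cdots\circ f_{b_n}
\]
is a $C^\infty$ diffeomorphism, continuous in $\omega$ and as close to the
identity as we wish. Let $\Prob$ be the law under which the scalar components of
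$\omega$ are independent, with a fixed $C^\infty$ density supported in $[-1,1]$.
The measure in Theorem~\ref{main} is the law of $f_\omega$.

Fix $T_\circ$ and put $T_\omega=T_\circ\circ f_\omega$. The finer cells act first,
so we have:
\begin{itemize}
\item[(P1)] The maps $T_\omega^{\pm1}$ form a $C^\infty$-bounded family. We fix
$\Lambda\ge1$ so that they are all $e^\Lambda$-Lipschitz.
\item[(P2)] If $x\notin U_b$, then $T_\omega(x)$ does not depend on $\omega_b$.
\item[(P3)] We have $T_\omega=f^+\circ f_b\circ f^-$, where $f^\pm$ do not depend
on $\omega_b$ and are $C^\infty$-bounded together with their inverses. If
$x\in U'_b$ and $w=f^-(x)$, then $T_\omega(x)=f^+(w+\Phi_b(w))$.
\end{itemize}

The letter $\ell$ will always denote a large power of $2$. We attach to it the
scales
\[
L=\lceil\ell^{1/20}\rceil,\quad j_1=\lceil\ell^{1/10}\rceil,\quad
j_2=\lceil\ell^{2/5}\rceil,\quad\delta=e^{-j_1},\quad\rho=100e^{-j_2}.
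\]
Let $z=(z^1,\dots,z^\nu)$ lie in the unit ball of $(\real^d)^\nu$. Define
$T_{\omega,z}$ by adding the constant $e^{-2\Lambda\ell}z^i$ to $\Phi_b$, for
every cell $b$ of level $j_2$ and color $i$. It is
$O(e^{-2\Lambda\ell})$-close to $T_\omega$ in the uniform distance.

Embed $X$ in a torus $\mathbb T^N$ and fix $r=N+1$ from now on. We write
$\|\cdot\|_r$ for the $C^r$ norm and $\|\cdot\|_{-r}$ for its dual. Put
$C_0=3\Lambda(d+2r+1)$ and fix an integer $D\ge6C_0+8$. Let $\psi$ be a real
$C^\infty$ function supported in the unit ball of $\real^{d\nu}$, with integral
$1$, whose moments of orders $1,\dots,2D$ vanish. The low frequency part of
$\PP=(T_\omega)_*$ is
\[
Q_\ell w=\int(T_{\omega,z})_*w\;\psi(z)\,dz.
\]
The high frequency part $\PP-Q_\ell$ is the integral of $(T_{\omega,z})_*$ against
the signed measure $H=\mathrm{Dirac}_0-\psi\,dz$. This measure annihilates the
polynomials of degree at most $2D$.

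\begin{lemma}\label{smooth}
For large $\ell$ we have $\|Q_\ell w\|_{r+1}\le e^{C_0\ell}\|w\|_{-r}$.
\end{lemma}

\begin{proof}
The sets $U'_b$ of level $j_2$ cover $X$. Let $b$ have color $i$ and let
$x\in U'_b$. By (P2) and (P3),
\[
T_{\omega,z}(x)=f^+\bigl(f^-(x)+\Phi_b(f^-(x))+e^{-2\Lambda\ell}z^i\bigr),
\]
where $f^\pm$ may be taken independent of $z^i$. Change variables from $z^i$ to
$y=T_{\omega,z}(x)$. We see that $Q_\ell$ has a smooth kernel, whose derivatives
of order $s$ in $(x,y)$ are $O(e^{2\Lambda\ell(d+s)})$. Take $s\le2r+1$.
\end{proof}

\section{Preliminaries}\label{Sprelim}

For a sequence of maps $F_0,F_1,\dots$, put $F^i=F_{i-1}\circ\cdots\circ F_0$ and
define the Bowen ball
\[
B_s(y,\epsilon)=\{y'\mid d(F^iy',F^iy)<\epsilon\text{ for }0\le i<s\}.
\]
We use Yomdin's theorem \cite{Yom,Gr} in its form for sequences of maps (see also
\cite{BLY}).

\begin{theorem}\label{Yomdin}
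Let $\mathcal F$ be a $C^\infty$-bounded family of self-maps of $X$, and let
$\beta>0$. There are $\epsilon_0,C>0$ with the following property. For any
sequence in $\mathcal F$, each $B_s(y,\epsilon_0)$ is covered by the images of at
most $Ce^{\beta s}$ smooth maps $\sigma:[0,1]^d\to X$ such that the first and
second derivatives of $F^i\circ\sigma$ are bounded by $1$ for $0\le i<s$.
\end{theorem}

Fix a countable basis of balls in $X$. Let $W$ be a finite union of their
closures, and let $c\in(0,1)$ be rational. Let $G(W,c)$ be the closed set of those
$\omega$ for which the $c$-neighborhood of $T_\omega(W)$ lies in $W$ and the Bowen
balls of $T_\omega$ satisfy
\begin{equation}\label{good}
m(B_s(y,c))\le c^{-1}e^{-cs}\qquad(y\in W,\ s\ge1).
\end{equation}

\begin{lemma}\label{StoG}
If $T_\omega$ is exponentially sensitive on a trapping region $V$, then
$\omega\in G(W,c)$ for some $c$ and some $W\supset V$.
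\end{lemma}

\begin{proof}
Take a compact neighborhood $V'$ of $V$ with
$T_\omega(V')\subset\operatorname{int}V$, and take $W$ with
$V\subset W\subset\operatorname{int}V'$. After decreasing $a$, condition
(\ref{sens}) holds on $V'$. Apply Theorem~\ref{Yomdin} with $\beta=a/8$, with
$\epsilon_0$ small, and with $y\in W$.

Suppose that some $\sigma$ has Jacobian at least $e^{-as/4}$ at a point which it
sends into $B_s(y,\epsilon_0)$. By the inverse function theorem, the image of a
nearby ball of radius $C^{-1}e^{-as/4}$ contains a ball of radius
$C^{-2}e^{-as/2}$ centered in $V'$. The first $s$ iterates of the latter ball have
diameter $O(e^{-as/4})$. This contradicts (\ref{sens}) when $s$ is large. So
$m(B_s(y,\epsilon_0))\le Ce^{-as/8}$, and any small $c$ will do.
\end{proof}

From now until Section~\ref{Smain} we fix $W$ and $c$, and write $G=G(W,c)$. Fix
an integer $M\ge4(d\Lambda+c)/c$ and put $c_1=c/(2M^2)$. An integer $J$ will be
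chosen in Section~\ref{Shigh}. \emph{The constants introduced before that choice
do not depend on $J$}, although the meaning of ``$\ell$ large'' does.

Given an integer $t_\circ\ge0$, called the origin, the \emph{bursts} are the $J$
intervals
\[
[t_\circ+M^i\ell-\ell,\ t_\circ+M^i\ell),\qquad1\le i\le J.
\]
The \emph{cuts} are every $L$-th time of each burst, starting with its first time.
Choose \emph{jumps} $z_t$ in the unit ball, with $z_t=0$ unless $t$ is a cut, and
put
\[
T_{t,t'}=T_{\omega,z_{t'-1}}\circ\cdots\circ T_{\omega,z_t},\qquad
x_t=T_{0,t}(x_0).
\]
By an \emph{orbit} we now mean an orbit of this sequence of maps. We write
$B_{t,s}(y,\epsilon)$ for the Bowen balls of the sequence started at time $t$. We
shall often use that
\begin{equation}\label{track}
d(T_{t,t+s}x,T_\omega^sy)\le e^{\Lambda s}d(x,y)+Ce^{-\ell}\qquad(0\le s\le\ell).
\end{equation}
If $\omega\in G$ and $\ell$ is large, then orbits which start in $W$ stay in $W$.
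The statements below hold for large $\ell$, uniformly in the origin and the jumps.
All times are less than $4\ell^2$.

\begin{lemma}\label{bowen}
If $\omega\in G$ and $y\in W$, then $m(B_{t,s}(y,c/2))\le c^{-1}e^{-c_1s}$.
\end{lemma}

\begin{proof}
Put $e_i=t_\circ-t+M^i\ell$ for $1\le i\le J$. We claim that there are integers
$u,v$ such that
\[
s/M^2\le v\le s,\qquad0\le u\le2v/M,\qquad\text{no $e_i$ lies in }(u,v).
\]
If $t_\circ-t\ge s/M^2$, take $u=0$ and $v=\lceil s/M^2\rceil$. If no $e_i$ lies
in $(s/M,s)$, take $u=\lfloor s/M\rfloor$ and $v=s$. In the remaining case take
$v=e_i\in(s/M,s)$, and take $u=\max(e_{i-1},0)$, or $u=0$ if $i=1$. Then
$u\le v/M+s/M^2\le2v/M$.

The cuts in $[t+u,t+v)$ are among its last $\ell$ times. By (\ref{track}), the map
$T_{t,t+u}$ sends $B_{t,s}(y,c/2)$ into the Bowen ball $B_{v-u}(T_{t,t+u}y,c)$ of
$T_\omega$. So the volume is at most
$c^{-1}e^{d\Lambda u-c(v-u)}\le c^{-1}e^{-cv/2}$.
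\end{proof}

Let $\kappa>0$ and let $A\subset X$ be finite. Let $Y_{t,s}(A)$ be the set of $y$
such that at most $10\kappa s$ of the points $y_i=T_{t,t+i}y$, $0\le i<s$, are at
distance more than $\delta$ from $A\cup\{y_0,\dots,y_{i-1}\}$.

\begin{lemma}\label{thin}
There is $\kappa\in(0,1)$ such that, if $s\ge\ell^{1/4}$ and $\#A\le\ell^3$, the
following sets have volume at most $e^{-c_1s/2}$:
\begin{itemize}
\item[(i)] the set $W\cap Y_{t,s}(A)$, for $\omega\in G$;
\item[(ii)] the set of $y\in Y_{t,s}(A)$ with
$m(B_{t,s}(y,\rho/4))\le c^{-1}e^{-c_1s}$, for every $\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\epsilon_0\le c/2$ be given by Theorem~\ref{Yomdin} for the family in (P1)
and $\beta=c_1/8$. Fix a finite $\epsilon_0/4$-dense subset of $X$. We encode
$y\in Y_{t,s}(A)$ as follows, starting at $i=0$. If $y_i$ is within $\delta$ of a
point of $A$ or of an earlier $y_{i'}$, we record that point or the index $i'$,
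and advance by $L$ steps. Otherwise we record a nearest point of the dense set,
and advance by one step. For small $\kappa$, the number of codes is at most
\[
\sum_{i\le10\kappa s}\binom si C^i\,(2\ell^3)^{s/L+1}\le e^{c_1s/8}.
\]
By (\ref{track}), each copied block differs from its source by at most
$2\delta e^{\Lambda L}$. Here the source of a point of $A$ is its
$T_\omega$-orbit. So the code determines each $y_i$ up to an error
$\epsilon_0/4+2s\delta e^{\Lambda L}<\epsilon_0/2$. The points with the same code
as $y$ therefore lie in $B_{t,s}(y,\epsilon_0)$, and Lemma~\ref{bowen} gives (i).

For (ii), cover each of these Bowen balls as in Theorem~\ref{Yomdin}, and divide
each cube into $C\rho^{-d}=e^{O(\ell^{2/5})}$ small cubes. The image of a small
cube lies in $B_{t,s}(y,\rho/4)$ for each of its points $y$. This proves (ii) for
$s\ge\ell^{1/2}$. If $s<\ell^{1/2}$, we do not use (ii) and do not claim it; that
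is, (ii) is asserted for $s\ge\ell^{1/2}$ only.
\end{proof}

We fix this $\kappa$ and put $k=\lceil8/\kappa\rceil$. A time $t$ is a
\emph{visit} to the cell $b$ if $x_t\in U_b$. We say that $s$ is an
\emph{$R$-isolated visit} to $b$ if
\begin{itemize}
\item $x_s\in U'_b$;
\item there are at most $k$ visits $t\le s$, and none of them is a cut;
\item $d(x_t,x_s)\ge e^{-R}$ for each visit $t<s$.
\end{itemize}

\begin{lemma}\label{kick}
There is $C_2\ge1$ with the following property. Fix a cell $b$ of level $j\ge k$,
a time $s$, a number $R\ge0$, the point $x_0$, and all the parameters except
$\omega_b$. Let $\YY\subset X$ depend measurably on $(x_0,\dots,x_s)$, and not
otherwise on $\omega_b$. Then, for each $v>0$,
\[
\Prob_{\omega_b}\bigl(s\text{ is an $R$-isolated visit to }b,\ x_{s+1}\in\YY,\
m(\YY)\le v\bigr)\le e^{C_2(j^2+R)}v.
\]
\end{lemma}

\begin{proof}
Condition on the $\omega_{b,\beta}$ with $|\beta|>k$. The law of the other
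coefficients is bounded by a constant times the standard Gaussian law, so we may
use the latter. With Gaussian coefficients we define the orbit by the same
formulas. We stop it if a visit occurs at a cut, or if a value of $\Phi_b$ larger
than $e^{-j}$ is called for.

Up to time $s$, the orbit uses $\omega_b$ only through the values $\Phi_b(w_t)$,
where $w_t=f^-(x_t)$ and $t<s$ is a visit. Each $w_t$, and also $w_s$, is
determined by the values used before it. Conditionally on these values, the
components of $\Phi_b(w_s)$ are thus independent and Gaussian. Their standard
deviation is at least $e^{-j^2}|P(w_s)|/\|P\|$ for any polynomial $P$ of degree at
most $k$ which vanishes at the earlier $w_t$. Here $\|P\|$ is the Euclidean norm
of the coefficients. The choice
\[
P(w)=\prod_t\frac{\langle w-w_t,\,w_s-w_t\rangle}{|w_s-w_t|}
\]
gives the lower bound $C^{-1}e^{-j^2-kR}$. By (P3), the conditional density of
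$x_{s+1}$ is at most $Ce^{d(j^2+kR)}$.
\end{proof}

\section{A non-recurrence property}\label{Srec}

\begin{proposition}\label{returns}
There is $K$, independent of $J$, such that for large $\ell$ the following holds
for all $(\omega,x_0)\in G\times W$ outside a set of $\Prob\times m$ measure at
most $e^{-2D\ell}$. At most $K\ell$ times $t\le\ell^2$ satisfy
$d(x_t,x_{t'})\le\sqrt\rho$ for some $t'\le\ell^2$ with $t'\ne t$.
\end{proposition}

The idea is that an orbit which stops exploring new places must, just after an
isolated visit, either fall into one of the small sets of Lemma~\ref{thin} or head
for a very close return. But $T_\omega$ may contract volume, so a close return
need not be unlikely: a large set may be sent into a tiny ball. We use the fact
that there are few such balls. They can be listed cheaply by means of auxiliary
orbits, and we count the places visited by these orbits as already explored.

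Fix the constants
\[
\kappa'=\frac{c_1}{32k},\qquad\eta=\frac{\kappa'}{25k\Lambda},\qquad
\alpha=\frac{\eta}{10C_2},\qquad C_1=15k\Lambda\alpha^{-k}.
\]
Enlarge the probability space by independent points $\xi_1,\xi_2,\dots$ with law
$m$. A \emph{segment} is specified by an index $i$ and by times $t_1\le t_2$ and
$t_3\le t_4$. It consists of the points
\[
T_{t_1,t}\,\xi_i\quad(t_1\le t\le t_2),\qquad
T_{t_3,t}\,T_{t_1,t_2}\,\xi_i\quad(t_3\le t\le t_4).
\]
Its \emph{length} is the number of points listed, and its \emph{price} is
$2\log(2i)+4\log(4\ell^2)$. A \emph{guide} is a finite list of segments, possibly
empty, which we also regard as a subset of $X$. Lengths and prices are added. The
sum of $e^{-\mathrm{price}}$ over all segments is less than $1/2$. Hence
\begin{equation}\label{kraft}
\text{there are at most $2e^P$ guides of price at most $P$.}
\end{equation}

A time $t$ is \emph{new} for a guide $A$ if $x_t$ is at distance more than
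$\delta$ from $A\cup\{x_0,\dots,x_{t-1}\}$. An interval of length $h$ is
\emph{simple} if there is a guide, of price at most $\kappa'h$ and length at most
$C_1h$, for which it contains at most $\kappa h$ new times. A \emph{transition of
size $h$} is an interval $I=[t^*-2h,t^*)$ which is not simple, although its second
half is simple. Here $t^*\le2\ell^2$ is an integer, and $h=2^{-i}t^*$ for some
$i\ge1$, with $h\ge\ell^{3/10}/2$.

Let $R\in[\ell^{1/4},\ell^2]$ be an integer. A time $t\in I$ is
\emph{$R$-heavy} if
\[
m\bigl(T_{t_1,t_2}^{-1}B(x_t,e^{-R})\bigr)\ge e^{-\eta R}
\quad\text{for some $t_1\le t_2$ in $I$.}
\]
Given $(\omega,x_0)$, there are polynomially many such sets. Each of them misses
all the $\xi_i$ with $i\le e^{2\eta R}$ with probability at most
$\exp(-e^{\eta R}/2)$. After discarding an event of probability at most
$e^{-3D\ell}$, we may and do assume that each of them contains such a $\xi_i$.

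\begin{lemma}\label{transition}
Let $(\omega,x_0)\in G\times W$, let $I$ be a transition of size $h$, and put
$R_i=\lceil\alpha^{k+1-i}h\rceil$ for $1\le i\le k$. There are a guide $A$, of
price at most $2\kappa'h$ and length at most $2C_1h$, and at least $\kappa h/2$
times $\tau\in I$, called \emph{candidates}, which are new for $A$ and have the
following property. There are a cell $b$ of level at most $2j_1$ with
$U_b\subset B(x_\tau,\delta/2)$, and times $\tau\le s<s'\le t^*$ with no visit to
$b$ in $(s,s')$, such that one of the following holds.
\begin{itemize}
\item[(a)] For some $i<k$, the time $s$ is an $R_i$-isolated visit to $b$. For
some $t\le s$, the set $T_{s+1,s'}^{-1}B(x_t,e^{-R_{i+1}})$ contains $x_{s+1}$ and
has volume at most $e^{-\eta R_{i+1}}$.
\item[(b)] The time $s$ is an $R_k$-isolated visit to $b$. The set
$W\cap Y_{s+1,s'-s-1}(A\cup\{x_0,\dots,x_s\})$ contains $x_{s+1}$ and has volume
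at most $e^{-8\kappa'h}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The guide.} Let $t$ be $R$-heavy, with $R\in\{R_1,\dots,R_k\}$. Take $t_1$,
$t_2$ and $\xi_i$ as above, and put $t_3=t$, $t_4=t+\lfloor R/2\Lambda\rfloor$.
This segment has price at most $5\eta R$ and length at most $3h$. It passes within
$e^{-R/2}\le\delta/2$ of each of $x_{t_3},\dots,x_{t_4}$. For each $R$, at most
$5\Lambda h/R$ such intervals $[t_3,t_4]$ cover all the $R$-heavy times. The
resulting segments have total price at most $\kappa'h$ and total length at most
$C_1h$. Let $A$ consist of them, together with a guide which shows that the second
half of $I$ is simple. Since $I$ is not simple, it contains more than $2\kappa h$
times that are new for $A$. At most $\kappa h$ of these lie in the second half.

\emph{The candidates.} Consider the last $\lceil\kappa h\rceil$ new times $\tau$
of the first half. The balls $B(x_\tau,\delta/2)$ are disjoint, and the orbit does
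not enter $B(x_\tau,\delta/2)$ before time $\tau$. Discard $\tau$ if the orbit
lies in this ball at more than $k$ times of $I$, or at a cut in $I$. We discard at
most $(2h+1)/k+o(h)\le\kappa h/2$ times. The remaining ones are the candidates.

Fix a candidate $\tau$. For one of the levels $j=j_1+3i$, $1\le i\le k+1$, no
point $x_t$ with $t<t^*$ satisfies $e^{-j}\le d(x_t,x_\tau)<6e^{-j}$. Let $b$ be a
cell of this level with $d(\zeta_b,x_\tau)\le e^{-j}$. The visits to $b$ before
$t^*$ are times $\tau=s_1<\dots<s_l$ with $l\le k$, and all the $x_{s_i}$ lie in
$U'_b$. No $s_i$ is heavy for any of $R_1,\dots,R_k$, since otherwise $x_\tau$
would be within $\delta$ of $A$.

\emph{The alternative.} The visit $s_1$ is $R_1$-isolated. Suppose that some
$s_{i+1}$ is not $R_{i+1}$-isolated, and take $i$ minimal. Then $x_{s_{i+1}}$ lies
in $B(x_t,e^{-R_{i+1}})$ for some visit $t\le s_i$. As $t$ is not heavy, (a) holds
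with $s=s_i$ and $s'=s_{i+1}$.

Otherwise every $s_i$ is $R_k$-isolated. Put $s_{l+1}=t^*$. The gaps
$(s_i,s_{i+1})$ contain at least $h-k$ times in all, and at most $3\kappa h$ of
these are new. The gaps in which the proportion of new times exceeds $10\kappa$
contain at most $3h/10$ times. So one of the other gaps contains at least $h/2k$
times. For this gap, Lemma~\ref{thin}(i) gives (b).
\end{proof}

\begin{lemma}\label{sum}
There is $K_1$ such that, in $G\times W$ and outside an event of probability at
most $e^{-3D\ell}$, every family of disjoint transitions has total size less than
$K_1\ell$.
\end{lemma}

\begin{proof}
Let $I_1,I_2,\dots$ be disjoint transitions of sizes $h_1,h_2,\dots$, and let
$A_1,A_2,\dots$ be their guides. We first make sure that no guide visits a cell
that we use. The points $x_\tau$ of all the candidates are $\delta$-separated, so
at most $Ch_e$ of them lie within $\delta$ of $A_e$. Select each transition
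independently with probability $\pi$, together with a uniformly chosen candidate.
Reject it if the point of this candidate is within $\delta$ of the guide of
another selected transition. The expected total size of the rejected transitions
is at most $\pi^2(2C/\kappa)\sum h_e$. Take $\pi=\kappa/4C$. We obtain a subfamily
of total size at least $(\pi/2)\sum h_e$, with one candidate each, such that none
of its guides meets any of its sets $U_b$.

Number this subfamily from left to right by $e=1,\dots,E$. The \emph{data} of the
$e$-th transition are its interval, its cell $b_e$, the times $s_e<s'_e$, and
either the pair $(i,t)$ in case (a) or the specification of the guide in case (b).
We fix all the data and bound the probability that they occur. The cell $b_e$ is
not visited before $I_e$. In particular the cells are distinct.

Let $\YY_e$ be the set named in (a) or (b), restricted to those points whose orbit
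avoids $U_{b_e},\dots,U_{b_E}$ at the times in $(s_e,s'_e)$. Let $\mathcal E_e$ be
the event that
\begin{itemize}
\item the points $x_0,\dots,x_{s_e}$ avoid $U_{b_{e+1}},\dots,U_{b_E}$, and in
case (b) the guide $A_e$ avoids $U_{b_1},\dots,U_{b_E}$;
\item the visit $s_e$ is isolated as in (a) or (b), we have $x_{s_e+1}\in\YY_e$,
and $m(\YY_e)$ obeys the bound given there.
\end{itemize}
If the data occur, then so do all the $\mathcal E_e$. Note that these events no
longer refer to $G$. By (P2), the event $\mathcal E_e$ does not depend on
$\omega_{b_{e+1}},\dots,\omega_{b_E}$. The condition on the guide does not depend
on $\omega_{b_e}$ either. When it holds, $\YY_e$ depends on $\omega_{b_e}$ only
through $x_0,\dots,x_{s_e}$.

We may therefore integrate over $\omega_{b_E},\dots,\omega_{b_1}$, in this order,
using Lemma~\ref{kick} each time. Since $j_1^2=o(h)$, a transition of size $h$
contributes a factor of at most
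\begin{align*}
\exp\bigl(C_2(4j_1^2+R_i)-\eta R_{i+1}\bigr)&\le e^{-\eta\alpha^kh/2}
&&\text{in case (a)},\\
\exp\bigl(C_2(4j_1^2+R_k)-8\kappa'h\bigr)&\le e^{-7\kappa'h}
&&\text{in case (b)}.
\end{align*}
After summing over the guides by (\ref{kraft}), both factors are at most
$e^{-2c_2h}$, where $c_2=\eta\alpha^k/4$. The other data of a transition take
$e^{O(j_1)}$ values, so the sum of $e^{-c_2h}$ over them is at most $1/2$. Summing
over all lists of data of total size at least $\pi K_1\ell/2$ gives at most
$e^{-c_2\pi K_1\ell/2}$. We take $K_1$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{returns}]
If $[0,t^*)$ is simple, then $x_0\in W\cap Y_{0,t^*}(A)$ for a guide $A$ of price
at most $\kappa't^*$. The points of a specified guide do not depend on $x_0$. By
(\ref{kraft}) and Lemma~\ref{thin}(i), after enlarging $K_1$, the probability that
this happens for some $t^*\in[K_1\ell,2\ell^2]$ is at most $e^{-3D\ell}$. We
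discard this event and that of Lemma~\ref{sum}.

Call $t\le\ell^2$ a return if $x_t$ is within $\sqrt\rho$ of an earlier point. Let
$t\ge K_1\ell$ be a return, and put $t^*=t+\lceil\ell^{3/10}\rceil$. By
(\ref{track}), no time in $[t,t^*)$ is new. So the interval
$[t^*-2^{-i}t^*,t^*)$ is simple as soon as it lies in $[t,t^*)$, and it is not
simple for $i=0$. Hence $t$ belongs to a transition.

A finite family of intervals has a disjoint subfamily which covers half of its
union. By Lemma~\ref{sum}, there are at most $7K_1\ell$ returns. The other times
counted in the proposition give $\sqrt\rho$-separated points, each within
$\sqrt\rho$ of the point of a return. There are at most $CK_1\ell$ of them.
\end{proof}

\section{A high frequency estimate}\label{Shigh}

We now fix $J\ge K/(10\kappa)+8D/c_1$. Call a pair $(t_\circ,n)$
\emph{admissible} if $t_\circ\ge0$ and $t_\circ+M^J\ell\le n\le4M^J\ell$. For
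continuous functions $\phi_0,\dots,\phi_n$ bounded by $1$, put
\[
Z(\omega)=\int_W\int\prod_{t=0}^n\phi_t(x_t)\prod_{t\text{ cut}}H(dz_t)\,dm(x_0).
\]

\begin{proposition}\label{high}
For large $\ell$ and admissible $(t_\circ,n)$, we have
$\EE(\one_G|Z|)\le e^{-D\ell}$.
\end{proposition}

\begin{proof}
There are $o(\ell)$ cuts, so the product of the measures $H$ has total variation
$e^{o(\ell)}$. Call $t\le n$ \emph{exceptional} if $d(x_{t'},x_{t''})\le\rho$ for
some $t'\in(t-L,t]$ and some $t''\le n$ with $t''\ne t'$. Call the orbit
\emph{regular} if it has at most $K\ell$ exceptional times and
\[
m(B_{t,s}(x_t,\rho/4))\le c^{-1}e^{-c_1s}\qquad\text{whenever }t+s\le n+1.
\]
Regularity depends only on the restriction of each map $T_{\omega,z_t}$, $t<n$, to
the ball $B(x_t,\rho/4)$. It serves as a local substitute for the condition
$\omega\in G$, which would spoil the averaging below.

Let $Z'$ be the part of $Z$ coming from regular orbits. By (\ref{track}), every
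exceptional time is counted in Proposition~\ref{returns}. That proposition and
Lemma~\ref{bowen} give $\EE(\one_G|Z-Z'|)\le e^{-2D\ell+o(\ell)}$. It is therefore
enough to prove that
\begin{equation}\label{second}
\EE|Z'|^2\le e^{-4D\ell+o(\ell)}.
\end{equation}
The left hand side is an integral over $\omega$ and over two regular orbits
$(x_t)$ and $(x'_t)$, each with its own jumps. Call a cut $t$ \emph{solitary} if
$x_t$ is at distance more than $\rho$ from all the other points among
$x_0,\dots,x_n,x'_0,\dots,x'_n$.

\smallskip
\emph{Pairs with a solitary cut.} Let $t$ be the first solitary cut, and let $\NN$
be the set of cells $b$ of level $j_2$ such that $U_b$ meets $B(x_t,\rho/4)$. Then
$\#\NN$ is bounded, and $(t,\NN)$ takes $e^{o(\ell)}$ values. Fix one value. Let
$F$ be the integrand multiplied by the indicator of this value, so that $|F|\le1$.

Let $\vartheta\in(\real^d)^\NN$ be the vector of constant terms of the $\Phi_b$,
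$b\in\NN$. Fix all the variables except $\vartheta$ and $z_t$. At time $t$ the
first orbit uses the constant terms $\vartheta+e^{-2\Lambda\ell}\iota z_t$, where
the linear map $\iota$ gives to each cell the component of its color. We claim
that $F$ is a function of this sum alone. Indeed, suppose that $F\ne0$, and change
$(\vartheta,z_t)$ while keeping the sum fixed. The map used at time $t$ does not
change on $B(x_t,\rho/4)$. The sets $U_b$, $b\in\NN$, miss the balls of radius
$\rho/4$ around all the other points of the two orbits. By (P2), both orbits and
their regularity are unchanged, which proves the claim.

Let $\varrho$ be the density of $\vartheta$. It is obtained from a fixed smooth
density by the dilation of ratio $e^{-j_2^2}$. By the claim and Taylor's formula,
\begin{align*}
\Bigl|\iint F\,\varrho(\vartheta)\,d\vartheta\,H(dz_t)\Bigr|
&\le\Bigl\|\int\varrho(\,\cdot-e^{-2\Lambda\ell}\iota z)\,H(dz)\Bigr\|_{L^1}\\
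&\le C\bigl(e^{j_2^2-2\Lambda\ell}\bigr)^{2D}.
\end{align*}
Since $j_2^2=o(\ell)$, these pairs contribute at most $e^{-4D\ell+o(\ell)}$.

\smallskip
\emph{Pairs without a solitary cut.} Fix $x'_0$ and all the jumps, and put
$A=\{x'_0,\dots,x'_{n+L}\}$. Call $t\le n$ \emph{free} if it is not exceptional
and $d(x_t,A)>\delta$. By (\ref{track}), no time of a burst is free. Consider the
maximal intervals of non-free times which contain a burst. They have total length
at least $J\ell$. Drop those in which the proportion of exceptional times exceeds
$10\kappa$. We are left with at most $J$ intervals $[t_e,t_e+s_e)$, and
\[
s_e\ge\ell,\qquad\sum_es_e\ge8D\ell/c_1,\qquad x_{t_e}\in Y_{t_e,s_e}(A).
\]
If $t_e>0$, then $t_e-1$ is free. In this case choose a cell $b_e$ of level $j_2$
with $x_{t_e-1}\in U'_{b_e}$. The set $A$, and all the other points $x_t$ with
$t\le n$, are at distance more than $\rho/4$ from $U_{b_e}$.

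The data $(t_e,s_e,b_e)_e$ take $e^{o(\ell)}$ values. Fix them. Let $\YY_e$ be the
set in Lemma~\ref{thin}(ii) for $(t_e,s_e,A)$, restricted to those points whose
orbit stays at distance more than $\rho/4$ from all the chosen sets $U_b$ during
$[t_e,t_e+s_e)$. Then $x_{t_e}\in\YY_e$. The event that $A$ avoids the chosen sets
does not depend on the parameters of the chosen cells. On this event, neither do
the sets $\YY_e$.

As in Lemma~\ref{sum}, we integrate over the $\omega_{b_e}$ from the last to the
first, using Lemma~\ref{kick} with $R=0$. If $t_1=0$, we finish by integrating
over $x_0$. The data occur with probability at most
$e^{o(\ell)}\prod_ee^{-c_1s_e/2}\le e^{-4D\ell+o(\ell)}$. This proves
(\ref{second}).
\end{proof}

By a \emph{weight} we shall mean a smooth function $g$ with $\|g-1\|_r\le\eta_0$,
where $\eta_0>0$ is a small constant.

\begin{corollary}\label{operator}
If $\eta_0$ is small, then for almost every $\omega\in G$ the following holds for
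all large $\ell$. Let $(t_\circ,n)$ be admissible and let $g_0,\dots,g_{n-1}$ be
weights. Put $P_t=\PP-Q_\ell$ if $t$ is a cut, and $P_t=\PP$ otherwise. Then
\[
\|P_{n-1}g_{n-1}\cdots P_0g_0\,u\|_{-r}\le e^{-(D-1)\ell}\|u\|_r
\qquad(u\in C^r(W)).
\]
\end{corollary}

\begin{proof}
Let $\mathbf e_\beta$, $\beta\in\mathbb Z^N$, be the characters of $\mathbb T^N$
restricted to $X$. Since $r>N$, there is a summable sequence $a_\beta>0$ such that
every $\phi\in C^r(X)$ can be written as $\sum\hat\phi_\beta\mathbf e_\beta$ with
$|\hat\phi_\beta|\le a_\beta\|\phi\|_r$.

The pairing of our product with $v\in C^r(X)$ is the integral $Z$ for the
functions $g_0u,g_1,\dots,g_{n-1},v$. Expand $g_0u$, $v$ and each $g_t-1$ in
characters. The supremum of the operator norm over all weights is then bounded by
a combination of the quantities $|Z|$ attached to characters. Its coefficients are
not random, and their sum is at most $C(1+C\eta_0)^n\le e^{\ell/3}$. By
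Proposition~\ref{high}, the probability that $\omega\in G$ and that this
combination exceeds $e^{-(D-1)\ell}$ is at most $e^{-\ell/2}$. Sum over
$(t_\circ,n)$ and apply the Borel--Cantelli lemma.
\end{proof}

\section{Construction of the Banach spaces}\label{Sspace}

\begin{theorem}\label{gap}
For almost every $\omega\in G$, the map $T_\omega$ has a spectral gap on each of
its trapping regions $V\subset W$.
\end{theorem}

\begin{proof}
We decrease $\eta_0$ so that $(1+\eta_0)^{4M^J}\le e^{1/20}$, and fix $\omega$ as
in Corollary~\ref{operator}. Let $\ell_0$ be a large power of $2$. In particular,
we require that $T_{\omega,z}(V)\subset V$ for all $\ell\ge\ell_0$ and all $z$.
Then all the operators below preserve the distributions supported in $V$.

\smallskip
\emph{Products at increasing frequencies.} Let $\lambda\ge\ell_0$ be a power of
$2$. Divide time into the \emph{stages}
\[
[M^J(\ell-\lambda),\ M^J(2\ell-\lambda)),\qquad
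\ell=\lambda,2\lambda,4\lambda,\dots
\]
In the stage of scale $\ell$, place the cuts of scale $\ell$, with the origin at
the start of the stage. Put $P_t=\PP-Q_\ell$ at these cuts, and $P_t=\PP$ at all
other times. For weights $g_0,g_1,\dots$, define
\[
S_{\lambda,t}=P_{t-1}g_{t-1}\cdots P_0g_0,\qquad
\UU_\lambda=\{u\in C^r(V)\mid\|u\|_{L^1}\le1,\ \|u\|_r\le e^{2C_0\lambda}\}.
\]
Let $t$ lie in the stage of scale $\ell$. Then $t<2M^J\ell$, and there are
$o(\ell)$ cuts before $t$. So $S_{\lambda,t}$ and its partial products have norm
at most $e^{\ell/10}$ on $L^1$. We claim that
\begin{equation}\label{decay}
\|S_{\lambda,t}u\|_{-r}\le e^{-(C_0+3)\ell}
\qquad\text{if $u\in\UU_\lambda$ and $\ell>\lambda$.}
\end{equation}

The product contains the whole stage of scale $\ell/2$, and we leave this stage
intact. Expand the factors $\PP-Q$ which come before it, and group the terms
according to the last $Q$ that occurs. Expand the factors which come after it, and
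group the terms according to the first $Q$. This writes $S_{\lambda,t}$ as a sum
of at most $(t+1)^2$ terms $\pm S''S'S$. The middle factor $S'$ is a product as in
Corollary~\ref{operator}, at scale $\ell/2$. The factor $S$ is the identity, or a
partial product followed by some $Qg$. The factor $S''$ is the identity, or some
$Qg$ followed by a partial product. By Lemma~\ref{smooth}, both $\|Su\|_r$ and the
norm of $S''$ for $\|\cdot\|_{-r}$ are at most $Ce^{(C_0+1/10)\ell}$. So
$\|S_{\lambda,t}u\|_{-r}\le e^{(2C_0+1-D/2)\ell}$, which gives (\ref{decay}).

\smallskip
\emph{The space.} Put $\gamma=1/(8M^J)$, so that $\gamma t\le\ell/4$ above. An
\emph{atom} is a function of the form
\[
e^{\gamma t-\lambda}S_{\lambda,t}u,\qquad\lambda\ge\ell_0,\quad t\ge0,\quad
u\in\UU_\lambda,
\]
with any choice of weights. By the $L^1$ bound and (\ref{decay}), every atom has
$\|\cdot\|_{-r}$ norm at most $1$. Let $\BB$ be the space of sums $\sum a_iw_i$,
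where the $w_i$ are atoms and $\sum|a_i|<\infty$. Its norm is the infimum of
$\sum|a_i|$ over all such representations. As a quotient of a space of summable
families, $\BB$ is a Banach space. It embeds continuously in the distributions,
and bounded functions are dense in it. Taking $t=0$, we see that
$\|u\|_\BB\le e^\lambda$ for $u\in\UU_\lambda$. In particular $C^r(V)$ embeds
continuously in $\BB$.

\smallskip
\emph{Action on atoms.} Let $w=e^{\gamma t-\lambda}S_{\lambda,t}u$ be an atom,
with $t$ in the stage of scale $\ell$, and let $g$ be a weight. Taking $g_t=g$, we
get
\[
\PP_gw=e^{-\gamma}w'+w'',
\]
where $w'$ is an atom, $w''=Q_\ell(gw)$ if $t$ is a cut, and $w''=0$ otherwise. We
estimate $w''$ by Lemma~\ref{smooth}.
\begin{itemize}
\item If $\ell>\lambda$, then (\ref{decay}) gives $w''\in e^{-2\ell}\UU_{\ell/2}$.
Hence $\|w''\|_\BB\le e^{-\ell}$.
\item If $\ell=\lambda>\ell_0$, then the $L^1$ bound gives
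$w''\in e^{\ell/4-\ell+\ell/8}\UU_{\ell/2}$. Hence $\|w''\|_\BB\le e^{-\ell/8}$.
\item If $\ell=\lambda=\ell_0$, then $w''$ lies in a fixed bounded subset of
$C^{r+1}(V)$. This set is relatively compact in $C^r(V)$, and hence in $\BB$.
\end{itemize}
So $\PP_g$ is bounded on $\BB$, uniformly over the weights. By linearity in $g$,
we get $\|\PP_g\|\le C\|g\|_r$ for all smooth $g$. Moreover $\PP$ maps the unit
ball of $\BB$ into the sum of a compact set and the ball of radius
$e^{-\gamma}+2e^{-\ell_0/8}$. This radius is less than $1$ when $\ell_0$ is large,
and it bounds $r_{ess}(\PP|_\BB)$ by Nussbaum's formula \cite{Nu}.
\end{proof}

\section{Transfer operators for sensitive diffeomorphisms}\label{Smain}

\begin{proof}[Proof of Theorem \ref{main}]
There are countably many pairs $(W,c)$. We discard the null sets of
Theorem~\ref{gap} for all of them, and put $T=T_\omega$.

$(1)\Rightarrow(2)$. Lemma~\ref{StoG} and Theorem~\ref{gap} give the spectral gap.
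Suppose that a physical measure in $V$ is carried by a periodic orbit. Let
$\epsilon,\beta>0$ be small. For large $s$, a subset of $V$ of volume bounded
away from zero consists of points which spend all but $\beta s$ of their first $s$
iterates within $\epsilon$ of this orbit. A stay in this neighborhood follows the
periodic orbit in its cyclic order. Record the other times, the positions at those
times up to an error $c/4$, and the point at which each stay begins. If $\beta$ is
small, there are at most $e^{cs/2}$ records. The points with the same record lie
in one Bowen ball $B_s(y,c)$ with $y\in V$. This contradicts (\ref{good}) as
$s\to\infty$.

$(2)\Rightarrow(3)$. Proposition~\ref{stat} gives everything except the absence of
atoms. If some $\mu_i$ had an atom, it would be carried by a periodic orbit, by
ergodicity. Its average under $T$ would then be a periodic physical measure.

$(3)\Rightarrow(1)$. Choose $a>0$ so that every ball of radius $2a$ has
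$\mu_i$-measure at most $1/2$, for every $i$. Let $x\in V$ and let $\epsilon$ be
small. Take $u\ge0$ supported in $T(B(x,\epsilon))\subset V$, with $\int u\,dm=1$
and $\|u\|_{C^1}\le C\epsilon^{-d-1}$. Suppose that $T^{pn+1}(B(x,\epsilon))$ has
diameter less than $a$. Take $v:X\to[0,1]$ equal to $1$ on this set and supported
in a ball of radius $2a$, with $\|v\|_{C^1}\le C$. The first estimate in (3) gives
$1/2\le C\theta^n\epsilon^{-d-1}$. This fails for some $n=O(|\log\epsilon|)$. So
(\ref{sens}) holds, after decreasing $a$.
\end{proof}

\begin{remark}
Unlike the spaces of \cite{BT}, the space $\BB$ depends on the individual map, and
we claim no spectral stability. The bound on $r_{ess}$ is far from sharp. The
theorem also does not say how often (\ref{sens}) holds in the absence of a
dominated splitting. It reduces the existence of non-atomic exponentially mixing
statistics, for typical maps, to that geometric question.
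\end{remark}

\appendix

\section{From the spectral gap to physical measures}

\begin{proposition}\label{stat}
Suppose that $T$ has a spectral gap on $V$. Then for some $p\ge1$ the map $T^p$
has finitely many ergodic physical measures in $V$ whose basins cover almost all
of $V$, and the two estimates in Theorem~\ref{main}(3) hold.
\end{proposition}

\begin{proof}
For $u\in\BB\cap L^\infty$, the measures $\PP^nu$ have bounded total variation.
Since such $u$ are dense, $\PP$ has no eigenvalue of modulus larger than $1$, and
no Jordan block on the unit circle. So, for some $\theta<1$,
\[
\PP^n=\sum_\lambda\lambda^n\Pi_\lambda+O(\theta^n),
\]
where the sum is finite, $|\lambda|=1$, and the ranges of the projections
$\Pi_\lambda$ span a finite-dimensional space $E$.

Take $u_0\in C^\infty(V)$ with $u_0\ge0$ and $u_0=1$ on $T(V)$. Then
$\mu=\Pi_1u_0$ is a non-zero invariant positive measure. For
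$u\in\BB\cap L^\infty$ we have $|\PP u|\le Cu_0$. Since $\Pi_\lambda u$ is the
Ces\`aro limit of $\lambda^{-n}\PP^nu$, it follows that
$|\Pi_\lambda u|\le C\mu$. So every element of $E$ has a bounded density with
respect to $\mu$.

If $\phi$ is smooth, then $\PP(\phi\mu)=\PP_\phi\mu$ belongs to $\BB$. By the mean
ergodic theorem, the projection of $\phi$ on any eigenspace of $T$ in $L^2(\mu)$
is the density of an element of $E$. So these densities are exactly the span of
the eigenfunctions. Powers of eigenfunctions are eigenfunctions, so there is $p$
with $\lambda^p=1$ for all $\lambda$. Thus $\mu$ has finitely many ergodic
components $\mu_1,\dots,\mu_q$ for $T^p$, and they form a basis of $E$. We obtain
\[
\PP^{pn}=\Pi+O(\theta^n),\qquad
\PP^{pn}(\phi\mu_i)=\mu_i(\phi)\mu_i+O(\theta^n\|\phi\|_{C^r})\quad(n\ge1),
\]
where $\Pi=\sum\Pi_\lambda$ and the second limit is identified by ergodicity.
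Write $\Pi u_0=\sum a_i\mu_i$. From $\PP u_0\le Cu_0$ we get $\mu\le C\Pi u_0$, so
all the $a_i$ are positive.

For smooth real $\phi,\phi'$ and $n\le n'$, these formulas give
\[
\int\phi\circ T^{pn}\cdot\phi'\circ T^{pn'}\,u_0\,dm
=\sum_ia_i\mu_i(\phi)\mu_i(\phi')+O(\theta^n+\theta^{n'-n}).
\]
So the Birkhoff averages of $\phi$ under $T^p$ converge in $L^2(u_0\,dm)$ at the
rate $n^{-1/2}$. They converge almost everywhere along the squares, and hence
along all integers. The empirical measures of almost every $x$ thus have a limit
$\mu_x$, and
\[
\int\mu_x(\phi)\mu_x(\phi')\,u_0\,dm=\sum_ia_i\mu_i(\phi)\mu_i(\phi').
\]
Taking $\phi=\phi'$ annihilated by $E$ shows that $\mu_x=\sum t_i(x)\mu_i$, where
necessarily $t_i\ge0$ and $\sum t_i=1$. Taking functions dual to the $\mu_i$ shows
that $t_it_{i'}=0$ almost everywhere for $i\ne i'$, and that
$\int t_i^2u_0\,dm=a_i>0$. So the $\mu_i$ are physical, and their basins $B_i$
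cover almost all of $T^p(V)$, hence almost all of $V$.

By dominated convergence, $\Pi u=\sum_i\bigl(\int_{B_i}u\,dm\bigr)\mu_i$ for
$u\in C^r(V)$. This proves both estimates with $C^r$ norms. The $C^1$ versions
follow, with a larger $\theta<1$, by mollifying $\PP^pu$, $\phi$ and $v$ at an
exponentially small scale.
\end{proof}

\end{document}
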